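\documentclass[a4paper,10pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Bo}{\mathrm{Bo}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\proet}{\mathrm{pro\acute{e}t}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Li}{Li}

\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[equation]{Corollary}
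\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{Nr}[equation]{}
\numberwithin{equation}{section}

\title[Flat bundles on proper rigid varieties]{Karoubi's secondary classes, the $p$-adic Borel regulator, and flat bundles on proper rigid varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth, proper rigid varieties over $\Q_p$ whose Berkovich spaces carry a multiple of any given homology class of any space, and we show that these classes remain visible in $p$-adic \'etale and in coherent cohomology. Consequently no non-zero characteristic class of flat bundles vanishes on all smooth, proper rigid varieties. In particular, the $p$-adic analogue of Reznikov's theorem fails in rigid geometry, for every prime and every weight $n\geq 2$. Moreover, every value of the $p$-adic regulator on higher K-theory is obtained by integrating the Chern character of a vector bundle along the fibres of a smooth, proper map.
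\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The rational Chern classes of a flat bundle vanish, and in their place one has secondary classes of odd degree. Karoubi's relative Chern character \cite{Kar} is the K-theoretic form of these classes. Over the complex numbers it yields Borel's regulator \cite{Borel, Hamida}. Over the ring of integers $R$ of a finite extension $K$ of $\Q_p$ it yields the $p$-adic Borel regulator of Huber and Kings \cite{HK, TammeBorel}, which is defined by classes
\[
b_n\in H^{2n-1}_{\mathrm{cont}}(\GL_r(R),K).
\]
Tamme \cite{Tamme} identified the relative Chern character of a smooth $R$-scheme with the syntomic regulator. Following an idea of Besser, he pointed out that Karoubi's construction really belongs to the rigid analytic generic fibre. One is thus led to ask which values these invariants can take on a rigid variety.

For projective varieties the answer is very restrictive. Reznikov \cite{Rez} proved Bloch's conjecture that the secondary classes of weight $n\geq2$ of a flat bundle on a smooth, projective complex variety $X$ are torsion. By Borel's theorem it follows that the map $H_{2n-1}(X(\C),\Q)\to K_{2n-1}(F)_\Q$ attached to a local system with coefficients in a number field $F$ is zero. Hence the $p$-adic classes $b_n$ of such a local system vanish as well. Reznikov's proof uses the K\"ahler condition, and his theorem fails for compact quotients of $\SL_2(\C)$. These quotients have no evident counterpart in rigid geometry. Moreover, some consequences of the K\"ahler condition, such as the degeneration of the Hodge--de Rham spectral sequence, hold for all smooth, proper rigid varieties over $K$ \cite{Scholze}. So one might expect Reznikov's theorem to hold for them, too.

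We show that the opposite is true: smooth, proper rigid varieties realize every homology class of every space. The main theorem reads as follows (see Theorem \ref{thm:main}, and \ref{notation} for the notation).

\begin{thm*}
For every $d\geq1$ there is a smooth, proper rigid variety $X_d$ over $\Q_p$ with the following property. Let $Y$ be a connected CW complex and $\alpha\in H_d(Y,\Z)$. Then there are a geometrically connected finite \'etale covering $X$ of $X_d$, a continuous map $\phi$ from the Berkovich space of $X$ to $Y$, an integer $k\geq1$, and, for every rigid space $S$, integration maps
\[
\textstyle\int\colon H^{i+d}(X\times S,\Z/p^m(t))\to H^{i}(S,\Z/p^m(t))
\]
such that $\int\phi^*c=k\,(c/\alpha)$ for all $c\in H^{i+d}(Y\times S,\Z/p^m(t))$.
\end{thm*}

There is a similar integration map on $H^d(X,\O_X)$. Taking for $Y$ the classifying space of a discrete group $G$, we find that every non-zero class in $H^d(G,\Q_p)$ is non-zero on some $G$-local system on a smooth, proper rigid variety (Corollary \ref{cor:all}). For Karoubi's classes we obtain the following (Corollary \ref{cor:Rez}).

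\begin{cor*}
For every prime $p$ and every $n\geq2$ there are a smooth, proper, geometrically connected rigid variety $X$ over $\Q_p$ and a $\Z_p$-local system $\LL$ on its Berkovich space, with associated flat bundle $E$, such that:
\begin{enumerate}
\item the $p$-adic Borel class $b_n(\LL)$ is non-zero in $H^{2n-1}_{\et}(X_{\C_p},\Q_p)$;
\item it is also non-zero in $H^{2n-1}_{\dR}(X/\Q_p)/F^n$, the target of the relative Chern character;
\item $\ch_n(E)$ is non-zero in $H^{2n}_{\et}(X,\Q_p(n))$. In particular, $[E]-\operatorname{rk}E$ has infinite order in $K_0(X)$.
\end{enumerate}
\end{cor*}

Allowing a parameter space $S$, we get more. Up to a non-zero rational factor, the \'etale regulator of any class in $K_d(\O(S))$ is the integral of the Chern character of a \emph{vector bundle} on $X\times S$ (Corollary \ref{cor:reg}). By Jouanolou's trick this covers the \'etale regulators of smooth, projective schemes considered in \cite{Tamme}.

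Our varieties are not algebraic. The results therefore say nothing about Parshin's conjecture, on which the model independent description of the syntomic regulator in \cite{Tamme} depends. Nor do they bear on the injectivity of the $p$-adic Borel regulator for number fields: we only need, and prove, that it is not identically zero on $K_{2n-1}(\Z_p)$.

\smallskip

The construction combines several known ideas. Dividing an open subset of an infinite toric variety by a group of algebraic units goes back to the Inoue--Hirzebruch surfaces \cite{Inoue}, and was carried to higher dimensional complex manifolds by Tsuchihashi \cite{Tsu} and Sankaran \cite{San}. That complements of coordinate subspace arrangements lead to compact complex manifolds with complicated topology is known from the work of Bosio and Meersseman \cite{BM}. Rigid spaces fibred over integral affine manifolds appear in \cite{KS}, and non-archimedean Hopf surfaces in \cite{Vos}. The topological input is Gaifullin's realization theorem \cite{Gai}. What we add is the use of a \emph{real} subspace arrangement as the tropical base, its compactification by means of a real quadratic unit, and the integration maps with $p$-torsion coefficients.

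There are two related lines of work. Kapovich and Koll\'ar \cite{KK} realize arbitrary finite complexes as dual complexes of normal crossing varieties, but these do not come with a smoothing. Pan and Petrov \cite{PP} have studied the classes $b_n(\LL)$ of \'etale local systems in the absolute cohomology of varieties over non-closed fields, where they are often non-zero. Part (1) of the Corollary concerns geometric cohomology, and we know of no earlier example of its kind.

\smallskip

The paper is organized as follows. Section \ref{sec:toric} collects the facts from toric and tropical geometry that we use, including Gaifullin's theorem. Section \ref{sec:reg} recalls the regulators and proves the non-vanishing lemma. The varieties $X_d$ are built in Section \ref{sec:constr}. In Section \ref{sec:comp} we compare their cohomology with that of their tropical base. The key point is that, on a perfectoid torus, the constant term of a Laurent series commutes with Frobenius. The main theorem and its applications follow quickly from this.

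\subsection{Notation}\label{notation}
We fix a prime $p$ and normalize $|p|=p^{-1}$. Rigid spaces are taken over $\Q_p$ or a complete extension of it, and products are over $\Q_p$. Topological statements refer to the Berkovich space. Cohomology of a rigid space or a scheme with finite coefficients is \'etale cohomology, and
\[
H^*(S,\Q_p(t)):=\bigl(\varprojlim\nolimits_m H^*(S,\Z/p^m(t))\bigr)\otimes\Q.
\]

Let $\Lambda=\Z/p^m(t)$. For a space $Y$ with singular chain complex $C_*(Y)$ we write $H^*(Y\times S,\Lambda)$ for the cohomology of $R\Hom(C_*(Y),R\Gamma(S,\Lambda))$. A class $\alpha\in H_d(Y,\Z)$ defines the slant product $c\mapsto c/\alpha$ from $H^{i+d}(Y\times S,\Lambda)$ to $H^i(S,\Lambda)$. If $Y$ is a compact manifold with boundary, the complex above is $R\Gamma(Y,\Z)\otimes^LR\Gamma(S,\Lambda)$. So a continuous map from a rigid space $X$ to $Y$ induces, by cup product, a pullback to $H^*(X\times S,\Lambda)$. All maps $\phi$ below factor through such a manifold.

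\section{Preliminaries on toric geometry}\label{sec:toric}

Let $N$ be a lattice with dual $M$, and let $T=\Spec\Q_p[M]$. The tropicalization map $\trop\colon T^\an\to N_\R$ is defined by $|\chi(x)|=p^{-\langle\chi,\trop(x)\rangle}$ for $\chi\in M$.

\begin{Nr}[Fans]\label{Nr:fans}
Fans consist of strongly convex rational polyhedral cones in $N_\R$ and may be infinite. Let $\Sigma$ be a smooth fan. The toric variety $T_\Sigma$ is smooth, separated, and locally of finite type. The spaces
\[
N_\sigma=\Hom(\sigma^\vee\cap M,\R\cup\{\infty\})\cong(\R\cup\{\infty\})^a\times\R^b,\qquad \sigma\in\Sigma,\ a=\dim\sigma,
\]
glue to a Hausdorff topological manifold with boundary $N_\Sigma$. Its interior is $N_\R$, and its boundary $\partial N_\Sigma$ is the union of the strata $N_\R/\R\sigma$ for $\sigma\neq0$. The closure $\ol\sigma\cong[0,\infty]^a$ of $\sigma$ is compact. Tropicalization extends to a proper, surjective map
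\[
\trop\colon T_\Sigma^\an\to N_\Sigma
\]
with geometrically connected fibres, cf.\ \cite[\S3]{Payne}. It is equivariant for all automorphisms of $N$ that preserve $\Sigma$.
\end{Nr}

\begin{Nr}[Polytopes]\label{Nr:polytopes}
For a non-empty rational polytope $P\subseteq N_\R$ and $\chi\in M_\Q$ put $|\chi|_P=\max_{u\in P}p^{-\langle\chi,u\rangle}\in p^\Q$. Then $U_P:=\trop^{-1}(P)$ is affinoid. Its functions are the Laurent series $\sum_{\chi\in M}c_\chi\chi$ with $|c_\chi||\chi|_P\to0$, and the spectral norm of such a series is $\max|c_\chi||\chi|_P$ \cite[\S3.1]{EKL}.
\end{Nr}

\begin{Nr}[Properness]\label{Nr:proper}
Suppose that a Berkovich space is compact, Hausdorff, and locally isomorphic to open subsets of analytifications of smooth varieties. Then it is separated and without boundary, hence proper \cite[\S\S1.4, 1.5]{Berk}. It corresponds to a smooth, proper rigid variety \cite{Temkin}.
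\end{Nr}

\begin{Nr}[The permutohedron]\label{Nr:perm}
Fix $d\geq1$. Let $\mathscr I$ be the set of non-empty proper subsets of $\{0,\dots,d\}$. For $I\in\mathscr I$ let $e_I$ be the class of its characteristic vector in $\Z^{d+1}/\Z(1,\dots,1)$. The cones spanned by the $e_I$, with $I$ running through a chain in $\mathscr I$, form a smooth fan. It is the normal fan of the permutohedron $\Pi$, whose facets $\Pi_I$ are thus indexed by $\mathscr I$. Put
\begin{align*}
L&=\{a\in\Z^{\mathscr I}\mid \textstyle\sum_I a_Ie_I=0\},\\
\mathscr C&=\{x\in\R^{\mathscr I}\mid\text{the } I\text{ with }x_I=0\text{ form a chain}\}.
\end{align*}
Since the vectors of complementary subsets add up to zero, we have
\begin{equation}\label{eq:one}
\mathbf 1:=(1,\dots,1)\in L.
\end{equation}
By Cox's quotient construction \cite{Cox}, $\mathscr C$ is a principal $(L\otimes\R^\times)$-bundle over the real points of the toric variety of $\Pi$. Hence $\mathscr C$ is a principal $(L\otimes\R_{>0})$-bundle over a closed $d$-manifold $Z$. The moment map \cite[\S4.2]{Fulton} identifies $Z$ with the connected space obtained from $\Pi\times\{\pm1\}^{\mathscr I}$ by gluing along $\Pi_I$ any two copies of $\Pi$ that differ only in the $I$-th sign, cf.\ \cite{DJ}.
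\end{Nr}

\begin{thm}[Gaifullin]\label{thm:Gai}
Let $Y$ be a connected CW complex and $\alpha\in H_d(Y,\Z)$. There are a connected, oriented finite covering $Z'$ of $Z$, a continuous map $f\colon Z'\to Y$, and an integer $k\geq1$ with $f_*[Z']=k\alpha$.
\end{thm}

\begin{proof}
This is proved in \cite{Gai} with $Z$ replaced by Tomei's manifold \cite{Tomei}. The latter is orientable, and it is obtained from $\Pi\times\{\pm1\}^d$ by gluing along $\Pi_I$ the copies that differ only in the $|I|$-th sign. The members of a chain have distinct cardinalities. So the homomorphism $\{\pm1\}^{\mathscr I}\to\{\pm1\}^d$ given by $I\mapsto|I|$ makes $Z$ a finite covering of Tomei's manifold. We take for $Z'$ a component of its fibre product with Gaifullin's covering.
\end{proof}

\section{Preliminaries on regulators}\label{sec:reg}

\begin{Nr}[The \'etale regulator]\label{Nr:etale}
Vector bundles on a locally ringed topos over $\Q$ have \'etale Chern classes \cite{Groth}. They are functorial, and the Chern character is additive. Let $A$ be a commutative $\Q$-algebra. The tautological representation of the discrete group $\GL_r(A)$ gives compatible classes
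\[
n!\,\ch_n\in H^{2n}(B\GL_r(A)\times\Spec A,\Z/p^m(n)).
\]
Let $\xi\in K_d(A)$ with $d\geq1$, and let $\alpha\in H_d(\GL_r(A),\Z)$ represent its Hurewicz image. The \'etale regulator of $\xi$ is
\[
\ch^{\et}_{n,d}(\xi)=\ch_n/\alpha\in H^{2n-d}(\Spec A,\Q_p(n)),
\]
cf.\ \cite{Soule}.
\end{Nr}

\begin{Nr}[The $p$-adic Borel regulator]\label{Nr:Borel}
Let $K$ be a finite extension of $\Q_p$ with ring of integers $R$, and let $r\geq n\geq2$. Under Lazard's isomorphism, the class $b_n\in H^{2n-1}_{\mathrm{cont}}(\GL_r(R),K)$ corresponds to the antisymmetrization of the cochain
\[
(x_1,\dots,x_{2n-1})\mapsto\operatorname{tr}(x_1\cdots x_{2n-1})
\]
on $\mathfrak{gl}_r(K)$, times a non-zero rational number depending only on $n$. Evaluating $b_n$ on Hurewicz images defines $r_{\Bo}\colon K_{2n-1}(R)\to K$ \cite{HK}. We use the following facts.

\noindent(i) The map $r_{\Bo}$ is a non-zero rational multiple of the syntomic regulator. The \'etale regulator $K_{2n-1}(R)\to H^1(K,\Q_p(n))$ is a non-zero rational multiple of $\exp\circ\,r_{\Bo}$ \cite{HK, Tamme}. Here $\exp\colon K\to H^1(K,\Q_p(n))$ is the Bloch--Kato exponential, which is bijective for $n\geq2$ \cite[3.9]{BK}.

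\noindent(ii) Restriction of scalars $\GL_r(R)\to\GL_{r[K:\Q_p]}(\Z_p)$ pulls $b_n$ back to $\Tr_{K/\Q_p}b_n$. This is clear from the Lie algebra cochain. So $r_\Bo$ turns the transfer into the trace.

\noindent(iii) Let $\zeta\neq1$ be a root of unity of order prime to $p$, and let $K=\Q_p(\zeta)$. There is a class in $K_{2n-1}(\Z[\zeta])$ whose syntomic regulator is a non-zero rational multiple of Coleman's polylogarithm $\Li_n(\zeta)$ \cite[Theorem 1.12]{BdJ}.
\end{Nr}

\begin{lemma}\label{lem:nonzero}
For every $n\geq2$ the map $r_\Bo\colon K_{2n-1}(\Z_p)\to\Q_p$ is not zero.
\end{lemma}

\begin{proof}
Write $\Tr$ for the trace from $\Q_p(\zeta)$ to $\Q_p$. By \ref{Nr:Borel} it suffices to find $\zeta$ as in (iii) with $\Tr\Li_n(\zeta)\neq0$. By \cite[\S7]{Coleman} we have
\[
\Li_n(\zeta)-p^{-n}\Li_n(\zeta^p)=\int_{\Z_p^\times}x^{-n}\,d\mu_\zeta,\qquad \mu_\zeta(a+p^l\Z_p)=\frac{\zeta^a}{1-\zeta^{p^l}}\quad(0\leq a<p^l).
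\]
Write $x^{-n}=1+p^sg(x)$, where $g\colon\Z_p^\times\to\Z_p$ is non-zero modulo $p$. Note that $g(1)=0$. The mass $\mu_\zeta(\Z_p^\times)=(1-\zeta)^{-1}-(1-\zeta^p)^{-1}$ has trace zero. Hence
\[
(1-p^{-n})\Tr\Li_n(\zeta)=p^s\,\Tr\int_{\Z_p^\times}g\,d\mu_\zeta.
\]
Let $\bar g$ be the reduction of $g$ modulo $p$, extended by zero to $\Z_p$. It is periodic modulo a power of $p$. Therefore $G(z)=\sum_{a\geq0}\bar g(a)z^a$ lies in $\F_p(z)$, its only pole on $\mathbf P^1$ is $z=1$, and the last integral reduces to $G(\bar\zeta)$.

Suppose that $\Tr\Li_n(\zeta)=0$ for all $\zeta$. Then every closed point of $\mathbf P^1_{\F_p}\setminus\{0,1,\infty\}$ splits in the Artin--Schreier covering $y^p-y=G$. By Chebotarev's theorem,
\[
G(z)=H(z^p)-H(z)
\]
for some $H=\sum_{a\geq0}h(a)z^a\in\F_p(z)$. The only pole of $H$ is $z=1$, so for large $l$ we have $h(a+p^l)=h(a)$ for all $a\geq1$. Comparing coefficients gives $h(pa)=h(a)$ for $a\geq1$, and $h(a)=-\bar g(a)$ for $p\nmid a$. Hence, for all $a\geq1$ prime to $p$,
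\[
\bar g(a)=-h(p^la)=-h(p^l)=\bar g(1)=0.
\]
This contradicts the choice of $g$.
\end{proof}

\section{The varieties $X_d$}\label{sec:constr}

We keep the notation of \ref{Nr:perm}.

\begin{Nr}[The cone]\label{Nr:cone}
Let $\epsilon=(3+\sqrt5)/2$. This is an algebraic unit whose conjugate is $\epsilon^{-1}$. Put $N=\Z[\epsilon]^{\mathscr I}$. The two real embeddings of $\Z[\epsilon]$ give a decomposition
\[
N_\R=V\oplus W,\qquad V=W=\R^{\mathscr I}.
\]
For $a\in\R^{\mathscr I}$ let $\epsilon^a$ be the diagonal matrix with entries $\epsilon^{a_I}$. We let
\[
\Gamma=\{\epsilon^a\mid a\in L\}\subseteq\GL(N).
\]
The element $\epsilon^a$ acts on $V\oplus W$ by $(x,y)\mapsto(\epsilon^ax,\epsilon^{-a}y)$. Consider the $\Gamma$-stable open cones
\[
\Omega=\mathscr C\times W,\qquad\Omega'=\mathscr C\times(W\setminus\{0\}).
\]

The principal bundle $\mathscr C\to Z$, $x\mapsto\bar x$, has contractible structure group, so it is trivial. Thus there is a continuous map $\lambda\colon\mathscr C\to L_\R$ with $\lambda(\epsilon^ax)=\lambda(x)+a$ for all $a\in L_\R$. We get a homeomorphism
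\begin{equation}\label{eq:coord}
\Omega\xrightarrow{\ \cong\ }Z\times L_\R\times W,\qquad(x,y)\mapsto(\bar x,\lambda(x),w),\quad w:=\epsilon^{\lambda(x)}y.
\end{equation}
In these coordinates $\Gamma\cong L$ acts only on the middle factor, by translations. By \eqref{eq:one}, the scalar $\epsilon^s\in\R_{>0}$ acts by
\[
(\bar x,\lambda,w)\mapsto(\bar x,\lambda+s\mathbf 1,\epsilon^{2s}w).
\]
We draw two conclusions. First, the function $h:=\|w\|$ on $\Omega$ is continuous, $\Gamma$-invariant, homogeneous of degree $2$, and positive exactly on $\Omega'$. Second, $\Gamma$ acts freely, properly discontinuously, and cocompactly on each of the spaces
\[
\{h\leq1\}\qquad\text{and}\qquad\Omega'/\R_{>0}\cong\{h=1\}.
\]
\end{Nr}

It remains to compactify $\Omega/\Gamma$ in the direction $h\to\infty$. This is done with a fan.

\begin{lemma}\label{lem:fan}
There is a $\Gamma$-stable smooth fan $\Sigma$ with support $\Omega'\cup\{0\}$ which has finitely many orbits of cones and is locally finite on $\Omega'$. Its non-zero cones have trivial stabilizers.
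\end{lemma}

\begin{proof}
Choose a $\Gamma$-invariant Riemannian metric on $\Omega'/\R_{>0}$. There is $\delta>0$ such that every $\gamma\neq1$ moves every point by at least $\delta$. By cocompactness we find rational simplicial cones $\sigma_1,\dots,\sigma_q\subseteq\Omega'\cup\{0\}$ of diameter less than $\delta/3$ whose translates cover $\Omega'$. These translates form a locally finite family on $\Omega'$.

We construct by induction a $\Gamma$-stable fan $\Sigma_j$ with support $\{0\}\cup\Gamma\sigma_1\cup\dots\cup\Gamma\sigma_j$ and with finitely many orbits, each of whose cones lies in a translate of some $\sigma_i$. Start with $\Sigma_0=\{0\}$. Given $\Sigma_j$, put $\sigma=\sigma_{j+1}$. Let $\Phi$ be the finite fan consisting of the cones of $\Sigma_j$ that meet $\sigma\setminus\{0\}$, together with their faces. The set $|\Phi|\cup\sigma$ has diameter less than $\delta$, so its translates meet each other only in $0$.

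Choose a finite arrangement of rational hyperplanes such that $\sigma$ and all cones of $\Phi$ are unions of cones of the arrangement. It cuts $|\Phi|\cup\sigma$ into a fan $\Psi$. A cone $\kappa\in\Sigma_j\setminus\Gamma\Phi$ meets $\Gamma\sigma$ only in $0$, and it meets $\Gamma|\Phi|$ in a union of proper faces. We subdivide these cones $\kappa$ in order of increasing dimension, by joining the subdivision already obtained on the boundary of $\kappa$ with the ray through the sum of its primitive generators. The resulting cones, together with $\Gamma\Psi$, form $\Sigma_{j+1}$.

Finally, we apply the usual desingularization by star subdivisions \cite[\S2.6]{Fulton} to $\Sigma_q$, subdividing at each step along a whole $\Gamma$-orbit of rays. This is possible since no cone contains two distinct translates of a ray. The process ends since there are finitely many orbits of cones. The stabilizers are trivial because all cones have diameter less than $\delta$.
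\end{proof}

Fix such a fan, and put $\ol\Omega:=\Omega\cup\partial N_\Sigma\subseteq N_\Sigma$.

\begin{lemma}\label{lem:action}
The set $\ol\Omega$ is open in $N_\Sigma$. The group $\Gamma$ acts on it freely, properly discontinuously, and cocompactly.
\end{lemma}

\begin{proof}
Let $x$ be a point of the stratum $N_\R/\R\sigma$, where $\sigma\neq0$. Let $\mathrm{St}(\sigma)$ be the union of the finitely many cones of $\Sigma$ that contain $\sigma$. Choose $v$ in the relative interior of $\sigma$. Since $\Omega'$ is open and $\Sigma$ is locally finite on it, $v$ is an interior point of $\mathrm{St}(\sigma)$. Adding a large multiple of $v$ to a lift of $x$, we get a lift $u\in N_\R$ in the interior of $\mathrm{St}(\sigma)$. Let $O$ be an open neighbourhood of $u$ in this interior. As $\mathrm{St}(\sigma)+\sigma\subseteq\mathrm{St}(\sigma)$, the open set $O+\sigma$ lies in $\mathrm{St}(\sigma)\setminus\{0\}\subseteq\Omega'$.

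Now $O+\ol\sigma$ is an open neighbourhood of $x$ in $N_\Sigma$, and its intersection with $N_\R$ is $O+\sigma$. So it lies in $\ol\Omega$, and $\ol\Omega$ is open. This neighbourhood is covered by the closures of the cones containing $\sigma$. It meets $\ol\kappa$ only if $\kappa$ meets $\mathrm{St}(\sigma)\setminus\{0\}$, which happens for finitely many $\kappa\in\Sigma$. Hence the sets $\ol\kappa\setminus\{0\}$ form a locally finite closed covering of the open set $\Omega'\cup\partial N_\Sigma$.

On each cone $\kappa$ the function $h(u)$ is bounded above and below by positive multiples of $\|u\|^2$. Therefore $h$ extends to a continuous map $\ol\Omega\to[0,\infty]$ with value $\infty$ on $\partial N_\Sigma$, and the sets $\ol\kappa\cap\{h\geq1\}$ are compact. They form a locally finite covering of $\{h\geq1\}$. The group $\Gamma$ permutes the non-zero cones freely and with finitely many orbits. So it acts properly discontinuously and cocompactly on $\{h\geq1\}$. By \ref{Nr:cone} the same holds on $\{h\leq1\}$, and hence on the union $\ol\Omega$ of these two closed invariant subsets. The action is free because $\Gamma$ is torsion free.
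\end{proof}

\begin{dfn}\label{dfn:X}
With $\trop\colon T_\Sigma^\an\to N_\Sigma$ as in \ref{Nr:fans}, we put
\[
X_d:=\trop^{-1}(\ol\Omega)/\Gamma.
\]
\end{dfn}

\begin{prop}\label{prop:proper}
The space $X_d$ is a smooth, proper rigid variety over $\Q_p$ of dimension $2^{d+2}-4$.
\end{prop}

\begin{proof}
The map $\trop$ is proper and equivariant. So by Lemma \ref{lem:action} the group $\Gamma$ acts freely, properly discontinuously, and cocompactly on the open subset $\trop^{-1}(\ol\Omega)$ of $T^\an_\Sigma$. The quotient is therefore a compact Hausdorff analytic space which is locally isomorphic to $T_\Sigma^\an$, and \ref{Nr:proper} applies. Its dimension is the rank $2|\mathscr I|$ of $N$.
\end{proof}

\begin{Nr}[Coverings]\label{Nr:cover}
The quotient $\ol\Omega/\Gamma$ is a compact manifold with boundary. By \eqref{eq:coord} its interior is $Z\times(L_\R/L)\times W$, and the inclusion of the interior is a homotopy equivalence. Let $Z'\to Z$ be a connected finite covering. Then
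\[
B:=Z'\times(L_\R/L)\times W
\]
is the interior of a connected finite covering $\ol B$ of $\ol\Omega/\Gamma$. Pulling back, we get a finite \'etale covering $X\to X_d$ with a proper, surjective map
\[
\tau\colon X\to\ol B.
\]
Its fibres are geometrically connected, hence so is $X$. The manifold $B$ has an atlas of charts in $N_\R$ whose transition maps are locally given by elements of $\Gamma\subseteq\GL(N)$. Over such a chart, $\tau$ is identified with $\trop\colon T^\an\to N_\R$.
\end{Nr}

\section{Comparison with the cohomology of the tropical base}\label{sec:comp}

\subsection{Constant terms}

The \'etale cohomology of $U_P$ with $p$-torsion coefficients is large, and the $U_P$ have no common point at which one could evaluate. We use the constant term of a Laurent series as a substitute for such a point. For the pro-\'etale site we refer to \cite{Scholze}.

\begin{Nr}\label{Nr:perfectoid}
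Let $P\subseteq N_\R$ be a non-empty rational polytope. Let $U_P^\infty\to U_P$ be the pro-\'etale covering obtained from the tower of the maps $[p^l]\colon T\to T$. It is compatible with inclusions of polytopes and with $\GL(N)$.

Let $S$ be a rigid space. The affinoid perfectoid objects $\widetilde S$ of $S_\proet$ whose perfectoid pair $(A,A^+)$ admits a $\C_p$-algebra structure form a basis of the topology \cite[\S4]{Scholze}. For $\chi\in M[1/p]$ choose $a_\chi\in\C_p^\flat$ with $|a_\chi|=|\chi|_P^{-1}$, taking $a_0=1$. Then
\[
D_P:=\bigoplus_{\chi\in M[1/p]}a_\chi A^{\flat+}\chi
\]
is a perfect subring of the group algebra $A^\flat[M[1/p]]$. Let $\varpi$ be a pseudo-uniformizer of $\C_p^\flat$. Let $A_P^\flat$ be the ring obtained from $D_P$ by completing $\varpi$-adically and inverting $\varpi$. It follows from \ref{Nr:polytopes}, as for the usual perfectoid torus \cite[Example 4.4]{Scholze}, that $U_P^\infty\times\widetilde S$ is affinoid perfectoid and that its tilt has ring of functions $A_P^\flat$.
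\end{Nr}

We write $W_m$ for the Witt vectors of length $m$ and $\varphi$ for their Frobenius.

\begin{lemma}\label{lem:ct}
There is a unique continuous $W_m(A^\flat)$-linear map
\[
\mathrm{ct}\colon W_m(A_P^\flat)\to W_m(A^\flat)
\]
which sends $1$ to $1$ and kills the Teichm\"uller lifts $[\chi]$ of all non-trivial monomials. It commutes with $\varphi$, with $\GL(N)$, and with changes of $P$, $\widetilde S$, and $m$.
\end{lemma}

\begin{proof}
The sum $\bigoplus_\chi[a_\chi]W_m(A^{\flat+})[\chi]$ is a subring of the group algebra $W_m(A^\flat)[M[1/p]]$. It is flat over $\Z/p^m$, and its reduction modulo $p$ is the perfect ring $D_P$. Hence it is equal to $W_m(D_P)$. We project to the summand $\chi=0$, complete $[\varpi]$-adically, and invert $[\varpi]$. This gives $\math{ct}$, and it shows that the $[\chi]$ span a dense submodule of $W_m(A_P^\flat)$. Uniqueness and the compatibilities can thus be checked on the $[\chi]$. For $\varphi$ one uses that $\varphi[\chi]=[\chi^p]$, and that $\chi^p$ is trivial only if $\chi$ is.
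\end{proof}

\subsection{The comparison}

Let $\tau\colon X\to\ol B$ be as in \ref{Nr:cover}.

\begin{prop}\label{prop:int}
Let $z\in H_d(\ol B,\Z)$.
\begin{enumerate}
\item For every rigid space $S$ there are homomorphisms
\[
\textstyle\int_z\colon H^{i+d}(X\times S,\Z/p^m(t))\to H^i(S,\Z/p^m(t)),
\]
compatible for varying $m$, such that $\int_z\tau^*c=c/z$ for every class $c\in H^{i+d}(\ol B\times S,\Z/p^m(t))$.
\item There is a linear form $\int_z\colon H^d(X,\O_X)\to\Q_p$ such that $\int_z\tau^*c=\langle c,z\rangle$ for every $c\in H^d(\ol B,\Q_p)$.
\end{enumerate}
\end{prop}

\begin{proof}
Represent $z$ by a cycle in $B$. Cover its support by finitely many rational polytopes $P_j$ in charts of $B$, so small that each $P_j$ lies in one chart together with all those that meet it. The non-empty intersections $P_J$ are then rational polytopes, well defined up to $\GL(N)$. Put $Q=\bigcup_jP_j$, and let $\mathscr N$ be the nerve of this covering. The cochain complex $C^*(\mathscr N)$ computes $R\Gamma(Q,\Z)$, and we may view $z$ as a class in $H_d(\mathscr N,\Z)$. The rigid space $X_Q=\tau^{-1}(Q)$ is admissibly covered by the affinoids $U_{P_j}$, whose intersections are the $U_{P_J}$.

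(2) By Tate's acyclicity theorem, $H^*(X_Q,\O)$ is computed by the \v Cech complex $\bigoplus_J\O(U_{P_J})$. Since the transition maps are monomial, taking constant terms maps this complex to $C^*(\mathscr N)\otimes\Q_p$. This map is left inverse to the inclusion of the constants, which induces $\tau^*$. We define $\int_z$ by restricting to $X_Q$, taking constant terms, and evaluating on $z$.

(1) The coverings $U_{P_J}^\infty$ glue to a pro-\'etale covering $X_Q^\infty\to X_Q$. Let $\pi$ be the projection from $X_Q^\infty\times S$ to $S$. On the pro-\'etale site of any rigid space one has the Artin--Schreier--Witt sequence
\[
0\to\Z/p^m\to W_m(\widehat\O^\flat)\xrightarrow{\varphi-1}W_m(\widehat\O^\flat)\to0.
\]
The sheaf $W_m(\widehat\O^\flat)$ has no higher cohomology on affinoid perfectoid objects. For $m=1$ both facts are contained in \cite[Lemma 5.10 and the proof of Theorem 5.1]{Scholze}, and the general case follows by d\'evissage. So by \ref{Nr:perfectoid}, the object $R\pi_*\Z/p^m$ on $S_\proet$ is represented by the total complex of the double complex of sheaves
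\[
\widetilde S\mapsto\bigoplus_J\Bigl[W_m(A^\flat_{P_J})\xrightarrow{\varphi-1}W_m(A^\flat_{P_J})\Bigr].
\]
By Lemma \ref{lem:ct}, the constant term maps this double complex to
\[
\widetilde S\mapsto\bigoplus_J\Bigl[W_m(A^\flat)\xrightarrow{\varphi-1}W_m(A^\flat)\Bigr],
\]
which represents $C^*(\mathscr N)\otimes\Z/p^m$. Again this map is left inverse to the inclusion of the constants.

We twist by $t$ and apply $R\Gamma(S_\proet,-)$. With finite coefficients, \'etale and pro-\'etale cohomology agree \cite[Corollary 3.17]{Scholze}. We obtain maps
\[
R\Gamma(X\times S,\Z/p^m(t))\to R\Gamma(X^\infty_Q\times S,\Z/p^m(t))\to C^*(\mathscr N)\otimes R\Gamma(S,\Z/p^m(t)),
\]
compatible for varying $m$. Their composition with $\tau^*$ is the restriction from $\ol B\times S$ to $Q\times S$. Evaluating on $z$ gives $\int_z$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
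Let $Y$ be a connected CW complex and $\alpha\in H_d(Y,\Z)$ with $d\geq1$. There are a geometrically connected finite \'etale covering $X$ of the smooth, proper rigid variety $X_d$, a continuous map $\phi\colon X\to Y$, and an integer $k\geq1$ with the following properties.
\begin{enumerate}
\item For every rigid space $S$ there are homomorphisms
\[
\textstyle\int\colon H^{i+d}(X\times S,\Z/p^m(t))\to H^i(S,\Z/p^m(t)),
\]
compatible for varying $m$, with $\int\phi^*c=k\,(c/\alpha)$ for every class $c\in H^{i+d}(Y\times S,\Z/p^m(t))$.
\item There is a linear form $\int\colon H^d(X,\O_X)\to\Q_p$ with $\int\phi^*c=k\langle c,\alpha\rangle$ for every $c\in H^d(Y,\Q_p)$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $f\colon Z'\to Y$ and $k$ as in Theorem \ref{thm:Gai}. Let $\tau\colon X\to\ol B$ be attached to $Z'$ as in \ref{Nr:cover}. The projection $B\to Z'$ extends, up to homotopy, to a map $q\colon\ol B\to Z'$. Put $\phi=f\circ q\circ\tau$, and let $z$ be the class of $Z'\times\{0\}\times\{0\}\subseteq B$. Then $(f\circ q)_*z=k\alpha$. So the maps $\int_z$ of Proposition \ref{prop:int} have the required properties.
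\end{proof}

\subsection{Applications}

If $Y=BG$ for a discrete group $G$, then $\phi$ classifies a $G$-torsor on the Berkovich space of $X$. As $\ol B$ is compact, we have $H^d(\ol B,\Q_p)=H^d(\ol B,\Z_p)\otimes\Q$. Hence every $c\in H^d(G,\Q_p)$ has a pullback $\phi^*c$ in $p$-adic \'etale cohomology. This is the characteristic class of the torsor defined by $c$.

\begin{cor}\label{cor:all}
Let $G$ be a group, $d\geq1$, and let $c\in H^d(G,\Q_p)$ be non-zero. There is a $G$-torsor on a smooth, proper, geometrically connected rigid variety $X$ over $\Q_p$ whose characteristic class $c$ is non-zero both in $H^d(X_{\C_p},\Q_p)$ and in $H^d(X,\O_X)$.
\end{cor}

\begin{proof}
Choose $\alpha\in H_d(G,\Z)$ with $\langle c,\alpha\rangle\neq0$, and take $X$, $\phi$, and $z$ as in the proof of Theorem \ref{thm:main}. We apply Proposition \ref{prop:int}, with $S=\Sp(\C_p)$ in part (1), to the pullback of $c$ to $\ol B$. In both cohomology theories we get $\int_z\phi^*c=k\langle c,\alpha\rangle\neq0$.
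\end{proof}

\begin{cor}\label{cor:reg}
Let $S$ be a rigid space, $A\to\O(S)$ a homomorphism of commutative $\Q$-algebras, and $\xi\in K_d(A)$ with $d\geq1$. There are a finite \'etale covering $X$ of $X_d$, a vector bundle $E$ on $X\times S$ with an integrable connection relative to $S$, and an integer $k\geq1$ such that for all $n$
\[
\textstyle\int\ch_n(E)=k\cdot\ch_{n,d}^{\et}(\xi)|_S\qquad\text{in }H^{2n-d}(S,\Q_p(n)).
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to $Y=B\GL_r(A)$ and a class $\alpha$ that represents the Hurewicz image of $\xi$. The resulting $\GL_r(A)$-torsor on $X$ defines a vector bundle $E$ on $X\times S$ whose transition matrices are locally constant along $X$. By functoriality of Chern classes, $\ch_n(E)$ is the pullback under $\phi$ of the universal class $\ch_n$ of \ref{Nr:etale}. Hence $\int\ch_n(E)=k\,(\ch_n/\alpha)$.
\end{proof}

\begin{rem}
Let $\mathscr Y$ be a smooth, projective $R$-scheme, and let $\Spec A\to\mathscr Y_K$ be a Jouanolou torsor with analytification $S$. Then $K_d(\mathscr Y_K)=K_d(A)$. By homotopy invariance and the comparison theorem \cite[\S3.8]{Huber}, we also have $H^*(\mathscr Y_K,\Q_p(n))=H^*(S,\Q_p(n))$. So Corollary \ref{cor:reg} describes the whole \'etale regulator on $K_d(\mathscr Y)$.
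\end{rem}

For a $\Z_p$-local system $\LL$ of rank $r\geq n$ we write $b_n(\LL)$ for the pullback of $b_n$ along its monodromy representation. If $\LL$ is a local system on the Berkovich space, this class lies in the cohomology of that space with coefficients in $\Q_p$. It then has images in both \'etale and de Rham cohomology.

\begin{cor}\label{cor:Rez}
Let $n\geq2$. There are a smooth, proper, geometrically connected rigid variety $X$ over $\Q_p$ and a $\Z_p$-local system $\LL$ on its Berkovich space such that, with $E=\LL\otimes\O_X$, the classes
\[
b_n(\LL)\in H^{2n-1}(X_{\C_p},\Q_p),\qquad b_n(\LL)\in H^{2n-1}_\dR(X/\Q_p)/F^n,
\]
and $\ch_n(E)\in H^{2n}(X,\Q_p(n))$ are all non-zero. The class $[E]-\operatorname{rk}E$ has infinite order in the Grothendieck group of vector bundles on $X$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:nonzero} there is $\xi\in K_{2n-1}(\Z_p)$ with $r_\Bo(\xi)\neq0$. Let $\alpha\in H_{2n-1}(\GL_r(\Z_p),\Z)$, with $r\geq n$, represent its Hurewicz image. Apply Theorem \ref{thm:main} to $\alpha$, and let $\LL$ be the local system classified by $\phi$. As in Corollary \ref{cor:all} we get
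\[
\textstyle\int b_n(\LL)=k\,r_\Bo(\xi)\neq0,
\]
both for $H^{2n-1}(X_{\C_p},\Q_p)$ and for $H^{2n-1}(X,\O_X)$. The map from de Rham cohomology to the latter group kills $F^n$. This proves the first two claims.

As in Corollary \ref{cor:reg}, with $S=\Sp(\Q_p)$, we have
\[
\textstyle\int\ch_n(E)=k\,\ch^\et_{n,2n-1}(\xi)\in H^1(\Q_p,\Q_p(n)).
\]
By \ref{Nr:Borel}(i) this is a non-zero multiple of $\exp(r_\Bo(\xi))\neq0$. The last claim follows since $\ch_n$ is additive, vanishes on trivial bundles, and takes values in a $\Q$-vector space.
\end{proof}

\end{document}
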